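\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{definition}{Definition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{notations}{Notations}
\numberwithin{definition}{section}
\numberwithin{equation}{section}
\def\B{{\mathbb B}}\def\S{{\mathbb S}}\def\D{{\mathbb D}}
\def\C{{\mathbb C}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}\def\R{{\mathbb R}}
\def\BB{{\mathcal B}}\def\PP{{\mathcal P}}\def\FF{{\mathcal F}}
\def\HH{{\mathcal H}}\def\RR{{\mathcal R}}\def\VV{{\mathcal V}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\overline{\B}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Bloch inner maps with wild boundary dynamics in $\C^N$}
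\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\geq2$. We show that an invertible ergodic transformation of a Lebesgue probability space is isomorphic to the boundary map of a measure-preserving inner map of the unit ball of $\C^N$ if and only if its entropy is infinite. The inner map can be taken in the little Bloch space, with arbitrarily small norm. In particular, a holomorphic self-map of the ball that is not an automorphism can induce, up to null sets, a measure-preserving bijection of the sphere.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

The aim of this paper is to determine how wild the dynamics induced on the unit sphere by a holomorphic self-map of the unit ball can be.

Let $\B_N$ and $\S_N$ be the open unit ball and the unit sphere of $\C^N$, with $\D=\B_1$ and $\T=\S_1$, and let $m_N$ be the normalised Lebesgue measure on $\S_N$. The Bloch norm of a holomorphic function or map $F$ on $\B_N$ is
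\[
\|F\|_{\BB}:=|F(0)|+\sup_{z\in\B_N}(1-|z|^2)|\RR F(z)|,\qquad \RR:=\sum_{k=1}^Nz_k\frac{\partial}{\partial z_k},
\]
and the little Bloch space $\BB_0(\B_N)$ is the closure of the polynomials for this norm. A holomorphic map $F:\B_N\to\B_N$ is \emph{inner} if its radial limit $F^*(\zeta)$ lies in $\S_N$ for $m_N$-a.e.\ $\zeta\in\S_N$. It is \emph{measure-preserving} if, in addition, $m_N$ is invariant under $F^*$. In that case $F(0)=\int F^*dm_N=0$, and $(\S_N,m_N,F^*)$ is a measure-preserving dynamical system.

For $N=1$, the study of these systems is a classical topic. By Loewner's lemma, every inner function that fixes the origin is measure-preserving. Unless it is a rotation, its boundary map is exact, hence mixing and not invertible (see Aaronson \cite{Aa}, Neuwirth \cite{Ne} and Pommerenke \cite{Pom}). Craizer \cite{Cr} proved that the entropy is finite exactly when $F'$ is in the Nevanlinna class, and that it then equals $\int\log|F'|\,dm_1$.

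For $N\geq2$, it was once conjectured that automorphisms are the only inner maps \cite[Section 19.1]{Ru}. This was disproved when Aleksandrov \cite{Al} and L{\o}w \cite{Lo} constructed non-constant inner functions, and Tomaszewski \cite{To} then obtained non-trivial measure-preserving inner maps. More recently, Charpentier, Espoullier and Zarouf \cite{CEZ} showed that quasi-all functions in $\BB_0(\B_N)$ have a universal radial behaviour. Their proof transports an approximation property from one large subset of $\S_N$ to another by means of a measure-preserving inner map $z\mapsto I(z)z$, where $I$ is an inner function of small Bloch norm. Maps of this form leave invariant each complex line through the origin, so that their dynamics is that of a family of inner functions of the disc. We are not aware of any earlier description of what can happen in general.

\medskip

Our main result gives a complete answer for invertible ergodic systems. In the statement, a \emph{system} is a measure-preserving transformation of a Lebesgue probability space, isomorphisms and invertibility are understood modulo null sets, and entropy is that of Kolmogorov and Sinai.

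\begin{maintheorem}
Let $N\geq2$.
\begin{enumerate}
\item Let $T$ be an invertible ergodic system of infinite entropy, and let $\eps>0$. There exists a measure-preserving inner map $F$ of $\B_N$, with components in $\BB_0(\B_N)$ and $\|F\|_{\BB}<\eps$, such that $(\S_N,m_N,F^*)$ is isomorphic to $T$.
\item If a measure-preserving inner map $F$ of $\B_N$ is not unitary, then $(\S_N,m_N,F^*)$ has infinite entropy.
\end{enumerate}
Consequently, an invertible ergodic system is isomorphic to the boundary map of a measure-preserving inner map of $\B_N$ if and only if its entropy is infinite.
\end{maintheorem}

The last assertion follows from (1) and (2) because a unitary map is never ergodic on $\S_N$ when $N\geq 2$: it preserves $|\langle\zeta,v\rangle|$ for each of its eigenvectors $v$. Both (1) and (2) fail in the disc. We shall also prove (1) for many non-ergodic systems (Theorem \ref{thm-real}).

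\medskip

We now describe the proof. Assertion (1) rests on a simultaneous approximation lemma, in which approximation on the sphere is understood in distribution (Lemma \ref{lem-approx}). Roughly speaking, by an arbitrarily small change in Bloch norm, one can spread each boundary value $P(\zeta)$ of a polynomial self-map of the ball according to any prescribed Jensen measure for $P(\zeta)$. As in \cite{Li} and \cite{CEZ}, the Bloch norm is controlled through the inner functions of Aleksandrov, Anderson and Nicolau \cite{AAN}. The passage from Jensen measures to analytic discs is due to Poletsky \cite{Pol} and to Bu and Schachermayer \cite{BS}.

The second ingredient has no analogue in one variable. A point of the disc has only one Jensen measure on the circle. A point of the ball has so many on the sphere that one can write a message in the choice of the measure, and read it, with high probability, from a single sample. Moreover, this can be done in such a way that the average of the measures used is exactly $m_N$ (Lemma \ref{lem-label}). We use this to store more and more of the system $T$ in the position of a point of the sphere. The scheme of successive improvements of a coding is borrowed from Ornstein's isomorphism theory \cite{Or}. Each improvement relies on the coupling and regeneration technique for Markov chains (see \cite{Nu}), and Austin's weak Pinsker theorem \cite{Au} provides the independent randomness that this requires.

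For (2), we first bound the entropy from below by the integral of the logarithm of the angular derivative. This is an analogue of one half of Craizer's theorem. We then check, with the classical Schwarzian derivative of projective geometry, that this integral is finite only for unitary maps.

\medskip

Section 2 contains the two analytic lemmas. The main theorem is proved in Section 3, and Section 4 collects some consequences and the questions that we leave open.

\begin{notations}{\rm
From now on $N\geq2$ is fixed, and we write $\B$, $\S$, $m$ for $\B_N$, $\S_N$, $m_N$. We denote by $\PP$ the set of holomorphic polynomial maps $P:\C^N\to\C^N$ with $P(0)=0$ and $P(\cB)\subset\B$. A probability measure $\nu$ on $\cB$ is a \emph{Jensen measure} for $a\in\B$ if $u(a)\leq\int u\,d\nu$ for every function $u$ plurisubharmonic near $\cB$; it suffices to test smooth $u$. The image of a measure $\nu$ under a map $Q$ is $Q_*\nu$, and $\|\nu\|$ is the total variation norm. Absolutely continuous measures on $\S$ are identified with elements of $L^1(m)$. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $N$, and indicate any further dependence by a subscript.}
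\end{notations}

\section{Simultaneous approximation and Jensen measures}

\subsection{Simultaneous approximation in distribution}

Our first goal is the following lemma.

\begin{lemma}\label{lem-approx}
Let $P\in\PP$ and let $(\nu_\zeta)_{\zeta\in\S}$ be a measurable family of probability measures on $\S$ such that $\nu_\zeta$ is a Jensen measure for $P(\zeta)$ for a.e.\ $\zeta$. There exists a sequence $(P_j)_j$ in $\PP$ such that
\begin{enumerate}[(i)]
\item $\|P_j-P\|_{\BB}\to0$;
\item for every $h\in L^1(m)$ and every $\vp\in C(\cB)$,
\[
\int_\S h(\zeta)\vp(P_j(\zeta))\,dm(\zeta)\to\int_\S h(\zeta)\Big(\int\vp\,d\nu_\zeta\Big)dm(\zeta).
\]
\end{enumerate}
\end{lemma}

We shall use two known results. The first is obtained from \cite[Theorem 2.3]{CEZ}, which is based on \cite{AAN} and \cite{Do}, by composing with an automorphism of the disc. The second is proved in \cite{Pol} and \cite{BS}.

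\begin{theorem}\label{thm-inner}
For every $\eta>0$ there is an inner function $I:\B\to\D$ with $I(0)=0$ and $\|I\|_{\BB}\leq\eta$.
\end{theorem}

\begin{theorem}\label{thm-pol}
Let $\vp\in C(\cB)$ be real-valued. For $a\in\B$, let $\hat\vp(a)$ be the infimum of $\int_\T\vp\circ\Gamma\,dm_1$ over all polynomial maps $\Gamma:\overline\D\to\B$ with $\Gamma(0)=a$. Then $\hat\vp$ is plurisubharmonic on $\B$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem-approx}]
By separability, it is enough to fix finitely many continuous functions $h$ and a continuous map $\Phi:\cB\to\R^p$, and to find elements of $\PP$ arbitrarily close to $P$ in Bloch norm for which the two sides of (ii), with $\vp=\Phi$, are arbitrarily close.

We first build a smooth family of discs. Fix $s<1$ close to $1$. Consider the countable set of polynomial maps $\gamma:\C\to\C^N$ with $\gamma(0)=0$ and coefficients in $(\mathbb Q+i\mathbb Q)^N$. Say that $\gamma$ is admissible at $\zeta\in\S$ if $sP(\zeta)+\gamma(\overline\D)\subset\B$. With the notation of Theorem \ref{thm-pol}, for a.e.\ $\zeta$ and all real $\vp\in C(\cB)$,
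\[
\hat\vp(sP(\zeta))\leq\int\hat\vp(sz)\,d\nu_\zeta(z)\leq\int\vp(sz)\,d\nu_\zeta(z).
\]
By the Hahn--Banach theorem, $\int\Phi(sz)\,d\nu_\zeta(z)$ can therefore be approximated, to any given accuracy, by a rational convex combination of the vectors $\int_\T\Phi(sP(\zeta)+\gamma)\,dm_1$ with $\gamma$ admissible at $\zeta$. These vectors are equicontinuous functions of $\zeta$. Divide almost all of $\S$ into countably many sets of small diameter, on each of which a single combination works. Subdivide each set in proportion to the weights of its combination, and discard a set of small measure. We obtain finitely many disjoint compact sets $E_i$, and maps $\gamma_i$ admissible at all points of $E_i$.

Admissibility is an open condition. So we may choose smooth functions $\chi_i:\C^N\to[0,1]$ with disjoint supports, such that $\chi_i=1$ on $E_i$ and $\gamma_i$ is admissible on $\S\cap\operatorname{supp}\chi_i$. Write
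\[
\Gamma(z,\lambda):=sP(z)+\sum_i\chi_i(z)\gamma_i(\lambda)=sP(z)+\sum_{k=1}^dc_k(z)\lambda^k.
\]
By convexity, $\Gamma(\S\times\overline\D)$ is a compact subset of $\B$. By construction, the integrals $\iint h(\zeta)\Phi(\Gamma(\zeta,\lambda))\,dm_1(\lambda)\,dm(\zeta)$ are as close as we wish to the right-hand side of (ii).

Next, let $I_j$ be inner functions with $I_j(0)=0$ and $\|I_j\|_\BB\to0$. For each $k\geq1$, $I_j^k$ tends to $0$ locally uniformly in $\B$, hence weak-star in $L^\infty(m)$. By Weyl's criterion, the distribution of $\zeta\mapsto(\zeta,I_j^*(\zeta))$ tends weakly to $m\times m_1$. Let $\mathcal C$ denote the Cauchy integral, and set $Q_j:=sP+\sum_k\mathcal C[c_kI_j^k]$. For $z\in\B$,
\[
\mathcal C[c_kI_j^k](z)-c_k(z)I_j^k(z)=\int_\S\frac{c_k(\zeta)-c_k(z)}{(1-\langle z,\zeta\rangle)^N}\,I_j^*(\zeta)^k\,dm(\zeta).
\]
The kernel is $O(|1-\langle z,\zeta\rangle|^{1/2-N})$, so it is bounded in $L^q(m)$ for some $q>1$, uniformly in $z$. Thus it depends continuously on $z\in\cB$ as an element of $L^1(m)$ (compare \cite[Section 6.5]{Ru}), and
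\begin{equation}\label{eq-unif}
Q_j(z)-\Gamma(z,I_j(z))\to0\quad\text{uniformly on }\B.
\end{equation}
Looking at boundary values, we get $\limsup_j\|Q_j\|_\infty<1$ and
\[
\int h\,\Phi(Q_j^*)\,dm\to\iint h\,\Phi(\Gamma)\,dm_1\,dm.
\]
Also $Q_j(0)\to0$.

It remains to control the Bloch norm. For $\zeta\in\S$ and $0\leq t<1$, consider the disc $\{\lambda\zeta:|\lambda-t|\leq(1-t)/2\}$. On this disc the oscillation of $I_j$ is $O(\|I_j\|_\BB)$ and that of $c_k$ is $O(1-t)$. Moreover $(1-|z|)I_j(z)\to0$ uniformly on $\B$. By \eqref{eq-unif}, the oscillation of $Q_j-sP$ on these discs tends to $0$ uniformly in $\zeta$ and $t$. Cauchy's estimate gives $\|Q_j-sP\|_\BB\to0$. Since dilations do not increase the Bloch norm, we conclude by taking a Taylor polynomial of high degree of $Q_j(s'z)-Q_j(0)$, with $j$ large and then $s'<1$ close to $1$.
\end{proof}

\subsection{Jensen measures that carry a label}

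The next lemma will show that certain perturbations of a Jensen measure are again Jensen measures. For $0<R<1$, let $v$ be the normalised volume measure on $R\B$, and set
\[
D(u):=\int_\S u\,dm-\int u\,dv.
\]

\begin{lemma}\label{lem-slack}
Let $u$ be smooth and plurisubharmonic near $\cB$.
\begin{enumerate}[(i)]
\item If $G\in C_c^\infty(R\B)$, then $|\int u\,\Delta G\,dv|\lesssim_R\|G\|_\infty D(u)$.
\item If $\theta\in L^\infty(v)$ annihilates all pluriharmonic polynomials, then $|\int u\,\theta\,dv|\lesssim_R\|\theta\|_\infty D(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R'=(1+R)/2$ and $A=\int_{R'\B}\Delta u$. By Green's formula,
\[
A\lesssim_R\int_\S\big(u(\zeta)-u(R'\zeta)\big)dm(\zeta)\leq D(u),
\]
and (i) follows by integration by parts.

For (ii), write $u=h-g$ on $R'\B$, where $h$ is harmonic and $g$ is a Green potential, so that $\|g\|_{L^1(R'\B)}\lesssim_RA$. Plurisubharmonicity gives $|\partial_i\bar\partial_ju|\leq\Delta u$. On $R\B$, the harmonic function $\partial_i\bar\partial_jh=\partial_i\bar\partial_ju+\partial_i\bar\partial_jg$ equals its convolution with a fixed radial bump function. Hence $|\partial_i\bar\partial_jh|\lesssim_RA$ there. Expand $h=\sum h_{p,q}$ in harmonic polynomials of bidegree $(p,q)$. These are orthogonal in $L^2(v)$, and
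\[
\sum_{i,j}z_i\bar z_j\partial_i\bar\partial_jh=\sum_{p,q}pq\,h_{p,q}.
\]
Thus $\|\sum_{pq\neq0}h_{p,q}\|_{L^2(v)}\lesssim_RA$. The terms with $pq=0$ are annihilated by $\theta$.
\end{proof}

Let $\tau(z):=|z_1|^2/|z|^2$. Given integers $L,n\geq1$, the \emph{label} of a point $\zeta\in\S$ is
\[
\ell_n(\zeta):=\lfloor Ln\tau(\zeta)\rfloor\bmod L\ \in\ \Z_L:=\Z/L\Z,
\]
and we set $A_{n,l}:=\{\zeta\in\S:\ell_n(\zeta)=l\}$. Since $N\geq2$, the distribution of $\tau$ under $m$ or $v$ is absolutely continuous. So, for every bounded $1$-periodic Borel function $q$, the functions $q(n\tau)$ tend weak-star to $\int_0^1q$, in $L^\infty(m)$ and in $L^\infty(v)$. In particular,
\begin{equation}\label{eq-weak}
L\one_{A_{n,l}}\to1\quad\text{weak-star in }L^\infty(m)\text{, as }n\to\infty.
\end{equation}

For $z=t\zeta$ with $0<t<1$ and $\zeta\in\S$, let $\Pi_z$ be the image under $\lambda\mapsto\lambda\zeta$ of the harmonic measure of $\D$ at $t$. For $k\in L^1(v)$, set $\Pi k:=\int\Pi_z\,k(z)\,dv(z)$. The operator $\Pi$ is positive, and it sends every unitarily invariant probability density to $m$. It is therefore a contraction from $L^1(v)$ to $L^1(m)$. It commutes with multiplication by bounded functions of $\tau$, and $\int u\,d(\Pi k)\geq\int uk\,dv$ if $k\geq0$ and $u$ is plurisubharmonic near $\cB$.

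Given $0<r<1$, we take $R=(1+r)/2$ and fix a smooth radial function $\phi\geq0$ with compact support in $\frac{1-r}2\B$, normalised so that $\int\phi\,dv=1$. For $a\in\cB$, we set
\[
\phi_a(z):=\phi(z-ra)\quad\text{and}\quad H_a:=\Pi\phi_a.
\]
The map $a\mapsto H_a$ is continuous from $\cB$ to $L^1(m)$. The family $(H_\zeta)_{\zeta\in\S}$ is an approximate identity: $\int H_\zeta\,dm(\zeta)=m$, and $H_\zeta$ concentrates at $\zeta$ as $r\to1$, uniformly in $\zeta$.

\begin{lemma}\label{lem-label}
Let $r,\eps\in(0,1)$ and $L\geq1$. There exist $\gamma\in(0,\eps)$, an integer $n_0$, a weakly open neighbourhood $\VV$ of $m$ among the probability measures on $\cB$, and a finite partition of $\cB$ into cells of diameter less than $\eps$ whose relative boundaries are $m$-null, with the following property, where $[a]$ denotes the cell containing $a$.

If $n\geq n_0$, $Q\in\PP$ and $Q_*m\in\VV$, then there is a measurable family of absolutely continuous probability measures $K(a,l)$ on $\S$, $a\in\cB$, $l\in\Z_L$, such that
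\begin{enumerate}[(i)]
\item $K(a,l)$ is a Jensen measure for $ra$, and $K(a,l)\geq\gamma m$;
\item $\|K(a,l)-L\one_{A_{n,l}}H_b\|\lesssim\eps$ whenever $[a]=[b]$;
\item if $M$ is a random point with law $Q_*m$, and $\ell$ is uniform on $\Z_L$ and independent of $[M]$, then $\E K(M,\ell)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\cB$ and $z\in R\B$, let
\[
g_a(z):=\left(\frac{1-|ra|^2/R^2}{|1-\langle z,ra\rangle/R^2|^2}\right)^{N+1}\quad\text{and}\quad k_a:=(1-\eps)\phi_a+\eps g_a.
\]
The measure $g_av$ is the image of $v$ under an automorphism of $R\B$ sending $0$ to $ra$. Hence $k_av$ is a Jensen measure for $ra$. Choose $\gamma\in(0,\eps)$ with $\eps g_a\geq4\gamma$ for all $a$. As cells, take the traces on $\cB$ of a grid of cubes, so small that $\|\phi_a-\phi_b\|_\infty\leq\gamma$ when $[a]=[b]$. Fix a point in each cell, and let $a^*$ be the one in $[a]$.

Let $q\geq0$ be a mollification of the $1$-periodic extension of $L\one_{[0,1/L)}$, at distance less than $\eps$ from it in $L^1(0,1)$. Then $\sum_lq(x-l/L)=L$. Let $\chi$ be the $1$-periodic function with mean zero such that $\chi''=q-1$. It satisfies $\sum_l\chi(x-l/L)=0$. The function $\tau$ is smooth and has no critical point off the closed null set $\{z_1=0\}\cup\{z_2=\dots=z_N=0\}$. Choose a smooth function $0\leq\omega\leq1$ that vanishes near this set, with $\int(1-\omega)\phi_a\,dv<\eps$ for all $a$. Define
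\[
G_{a,l}:=n^{-2}\phi_{a^*}\,\omega\,|\nabla\tau|^{-2}\chi(n\tau-l/L)\in C_c^\infty(R\B).
\]
Then $\sum_lG_{a,l}=0$ and, uniformly as $n\to\infty$,
\[
G_{a,l}\to0\quad\text{and}\quad\Delta G_{a,l}=\phi_{a^*}\,\omega\,\big(q(n\tau-l/L)-1\big)+O(1/n).
\]
Next, let $\theta:=\int k_a\,d(m-Q_*m)(a)$. By equicontinuity, $\|\theta\|_\infty$ is as small as we wish if $\VV$ is small. For a pluriharmonic polynomial $h$,
\[
\int h\theta\,dv=\int_\S\big(h(r\zeta)-h(rQ(\zeta))\big)dm(\zeta)=h(0)-h(rQ(0))=0.
\]
We set
\[
k_{a,l}:=k_a+(1-\eps)\Delta G_{a,l}+\theta\quad\text{and}\quad K(a,l):=\Pi k_{a,l}.
\]
Then $\int k_{a,l}\,dv=1$. If $n_0$ is large and $\VV$ is small, then
\begin{equation}\label{eq-k}
\big|k_{a,l}-(1-\eps)\phi_{a^*}\big(1-\omega+\omega\,q(n\tau-l/L)\big)-\eps g_a\big|\leq3\gamma.
\end{equation}
Thus $k_{a,l}\geq\gamma$ and $K(a,l)\geq\gamma m$. For $u$ smooth and plurisubharmonic near $\cB$, Lemma \ref{lem-slack} gives
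\begin{align*}
\int u\,dK(a,l)&\geq\gamma\int u\,dm+\int u\,(k_{a,l}-\gamma)\,dv\\
&\geq u(ra)+\big(\gamma-C_R\|G_{a,l}\|_\infty-C_R\|\theta\|_\infty\big)D(u).
\end{align*}
This proves (i), after increasing $n_0$ and shrinking $\VV$.

There are finitely many points $a^*$. So \eqref{eq-k}, the choice of $q$ and $\omega$, and the weak-star convergence noted before \eqref{eq-weak} show that, for $n$ large and $[a]=[b]$, the distance in $L^1(v)$ from $k_{a,l}$ to $z\mapsto L\one_{A_{n,l}}(z/|z|)\phi_b(z)$ is $\lesssim\eps$. Applying $\Pi$ gives (ii).

Finally, $G_{a,l}$ depends on $a$ only through $[a]$. In the situation of (iii), we thus have $\E G_{M,\ell}=0$ and $\E k_{M,\ell}=\int k_a\,dm(a)$. This density is unitarily invariant, so $\Pi$ sends it to $m$.
\end{proof}

\section{Wild inner maps of the ball}

\subsection{Realisation of the systems of infinite entropy}

Let $\Sigma$ be the shift on $[0,1)^\Z$, endowed with the product of Lebesgue measures. By Austin's theorem \cite{Au}, every invertible ergodic system is isomorphic to the product of a Bernoulli shift and an invertible system of entropy less than $1$. If the system has infinite entropy, so does the Bernoulli shift, which is then isomorphic to $\Sigma$ by Ornstein's theorem \cite{Or}. Assertion (1) of the main theorem is therefore a special case of the following one.

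\begin{theorem}\label{thm-real}
Let $T_0$ be any invertible system and let $\eps>0$. There exists a measure-preserving inner map $F$ of $\B$, with components in $\BB_0(\B)$ and $\|F\|_\BB<\eps$, such that $F^*$ is isomorphic to $\Sigma\times T_0$.
\end{theorem}

Throughout this subsection, $T=\Sigma\times T_0$ acts on $(X,\mu)$, where $X=[0,1)^\Z\times Y$, and $\E$ denotes integration against $\mu$. The coordinates of the first factor are denoted by $\xi_j$, so that $\xi_j\circ T=\xi_{j+1}$. Let $\FF_t$ be the $\sigma$-algebra generated by the projection onto $Y$ and by the $\xi_j$ with $j\leq t$. The $\FF_t$ together generate all measurable sets, $T^{-1}\FF_t=\FF_{t+1}$, and $\xi_{t+1}$ is independent of $\FF_t$.

We are looking for an isomorphism $\psi:X\to\S$ such that $\psi\circ T=F^*\circ\psi$. We shall obtain $(F,\psi)$ as a limit of pairs that satisfy this equation in a weaker sense.

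\begin{definition}
A \emph{model of order $t$} is a pair $(P,Z)$, where $P\in\PP$ and $Z:X\to\S$ is $\FF_t$-measurable with law $m$, with the following property. For some constant $c>0$, the conditional law of $Z\circ T$ given $\FF_t$ is almost surely absolutely continuous, bounded below by $cm$, and a Jensen measure for $P(Z)$.
\end{definition}

\begin{lemma}\label{lem-step}
Let $(P,Z)$ be a model of order $t$, let $f:X\to[0,1]$ be $\FF_t$-measurable, and let $\delta>0$. There exist a model $(P',Z')$ of order $t+1$ and a function $h\in C(\S)$ such that each of the quantities
\[
\|P'-P\|_\BB,\qquad\E|Z'-Z|,\qquad\E|P'(Z')-Z\circ T|,\qquad\E|h(Z')-f|
\]
is less than $\delta$.
\end{lemma}

\begin{proof}
Let $\kappa\geq cm$ be the conditional law of $Z\circ T$ given $\FF_t$, and let $\eps>0$. We shall make the four quantities $\lesssim\eps/c$.

\smallskip
\emph{Step 1: choice of $L$ and $r$.} The conditional law of $Z$ given $\FF_{t-1}$ is absolutely continuous. Hence so is the joint law of $(Z,\xi_{t-1})$, and the conditional law of $\xi_{t-1}$ given $Z$ has no atoms. By Rokhlin's theorem on independent complements \cite{Ro}, there is a variable $w$, uniform on $[0,1)$ and independent of $Z$, such that $(Z,w)$ generates $\FF_t$ modulo null sets.

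Let $\ell:=\lfloor Lw\rfloor$, seen as an element of $\Z_L$. Let $\kappa_0(\zeta,l)$ be the conditional law of $Z\circ T$ given $(Z,\ell)=(\zeta,l)$. For a.e.\ $\zeta$ and all $l$, it is absolutely continuous, bounded below by $cm$, and a Jensen measure for $P(\zeta)$. Moreover,
\begin{equation}\label{eq-total}
\frac1L\sum_l\int\kappa_0(\zeta,l)\,dm(\zeta)=m.
\end{equation}
By martingale convergence, we may fix $L$ to be a power of $2$ so large that
\[
\E\|\kappa-\kappa_0(Z,\ell)\|<\eps\quad\text{and}\quad\E|f-f_0(Z,\ell)|<\eps
\]
for some continuous $f_0:\S\times\Z_L\to[0,1]$. Set
\[
d(\zeta,\zeta'):=|\zeta-\zeta'|+\max_l|f_0(\zeta,l)-f_0(\zeta',l)|,\qquad\kappa_1(a,l):=\int\kappa_0(\zeta,l)\,dH_a(\zeta).
\]
Note that $\kappa_1(a,l)\geq cm$ for all $a\in\cB$. Since $(H_\zeta)$ is an approximate identity, we may fix $r$ so close to $1$ that $(1-r)(1+\|P\|_\BB)<\eps$, that $\int d(\zeta,\cdot)\,dH_\zeta<\eps$ for all $\zeta\in\S$, and that
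\begin{equation}\label{eq-k1}
\E\|\kappa-\kappa_1(Z,\ell)\|<2\eps.
\end{equation}

\smallskip
\emph{Step 2: choice of $P'$.} Let $\gamma$, $n_0$, $\VV$ and the cells be given by Lemma \ref{lem-label}. For a measure $\nu$ on $\cB$, write $\|\nu\|_*:=\sum_E|\nu(E)|$, where $E$ runs over the cells. Let $\nu_\zeta:=\kappa_0(\zeta,\ell_n(\zeta))$. By \eqref{eq-weak} and \eqref{eq-total}, as $n\to\infty$, the measure $\int\nu_\zeta\,dm(\zeta)$ tends to $m$ setwise, and
\[
\int L\one_{A_{n,l}}(\zeta)\,\nu_\zeta(E)\,dH_b(\zeta)\to\kappa_1(b,l)(E)
\]
for each cell $E$. The latter convergence is uniform in $b\in\cB$, because the $H_b$ form a compact subset of $L^1(m)$. For the same reason, when $n$ is large,
\begin{equation}\label{eq-d}
\int d(\zeta,\cdot)\,L\one_{A_{n,l}}\,dH_\zeta<2\eps,\qquad\zeta\in\S,\ l\in\Z_L.
\end{equation}
Fix a large $n\geq n_0$. Apply Lemma \ref{lem-approx} to $P$ and $(\nu_\zeta)$, and let $Q=P_j$ with $j$ large. The cells have $m$-null boundaries and the limit measures are absolutely continuous, so we can achieve
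\[
\|Q-P\|_\BB<\eps,\qquad Q_*m\in\VV,\qquad\|Q_*m-m\|_*<\eps,
\]
and $\|Q_*(L\one_{A_{n,l}}H_b)-\kappa_1(b,l)\|_*<\eps$ for all $b$ and $l$. The measures $K(a,l)$ of Lemma \ref{lem-label} then satisfy
\begin{equation}\label{eq-QK}
\|Q_*K(a,l)-\kappa_1(b,l)\|_*\lesssim\eps\quad\text{whenever }[a]=[b].
\end{equation}
We set $P':=rQ$, so that $\|P'-P\|_\BB<2\eps$.

\smallskip
\emph{Step 3: construction of $Z'$.} We claim that there exist an $\FF_{t+1}$-measurable map $Z':X\to\S$ and an $\FF_t$-measurable map $\ell':X\to\Z_L$ such that, with $M:=Q\circ Z'\circ T^{-1}$,
\begin{enumerate}[(a)]
\item $Z'$ has law $m$, and its conditional law given $\FF_t$ is $K(M,\ell')$;
\item $\mu([M]=[Z],\ \ell'\neq\ell)\leq2\eps$;
\item $\mu\big([Q(Z')]\neq[Z\circ T]\mid\FF_t\big)\leq\frac12\|Q_*K(M,\ell')-\kappa\|_*+2\gamma$.
\end{enumerate}
Condition (a) defines $Z'$ in terms of $Z'\circ T^{-1}$. To start this recursion we use regeneration times. For an integer $p\geq1$, let $U$ be the set of those $x\in[0,1)$ for which the fractional part of $px$ is less than $\gamma$. The sets
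\[
X_i:=\{\xi_{t-i}\in U,\ \xi_{t-i+1}\notin U,\dots,\xi_t\notin U\}\in\FF_t,\qquad i\geq0,
\]
form a partition of almost all of $X$, with $\mu(X_i)=\gamma(1-\gamma)^i$, and
\[
T^{-1}X_0=\{\xi_{t+1}\in U\},\qquad T^{-1}X_{i+1}=X_i\cap\{\xi_{t+1}\notin U\}.
\]
As $p\to\infty$, $\one_{X_i}$ tends weakly to the constant $\mu(X_i)$. Since $\|Q_*m-m\|_*<\eps$, we may fix $p$ so that
\begin{equation}\label{eq-quota}
\sum_{i,E,l}\Big|\mu\big(X_i\cap\{Z\in E,\ \ell=l\}\big)-\frac{\mu(X_i)\,Q_*m(E)}L\Big|\leq2\eps.
\end{equation}

On $T^{-1}X_0$, let $Z'$ be a function of $\xi_{t+1}$ that carries the normalised Lebesgue measure of $U$ to $m$. Assume that $Z'$ has been defined on $T^{-1}X_i$, and has law $m$ conditionally on this set. Then $M$ is defined and $\FF_t$-measurable on $X_i$, and has law $Q_*m$ conditionally on $X_i$.

For each cell $E$, divide $X_i\cap\{M\in E\}$ into $L$ sets of $\FF_t$ of equal measure $\mu(X_i)Q_*m(E)/L$, in such a way that the $l$-th one contains as much as possible of $X_i\cap\{M\in E,\ Z\in E,\ \ell=l\}$. Put $\ell'=l$ on the $l$-th set. Conditionally on $X_i$, the variable $\ell'$ is uniform and independent of $[M]$. Once this has been done for all $i$, (b) follows from \eqref{eq-quota}.

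We now define $Z'$ on $X_i\cap\{\xi_{t+1}\notin U\}$. Freeze the coordinates that generate $\FF_t$. Then $[Z\circ T]$ is a function of $\xi_{t+1}$ with finitely many values. Let $\alpha_E$ be the measure of the part of $[0,1)\setminus U$ where it equals $E$, and let $\beta_E$ be the mass that the positive measure $K(M,\ell')-\gamma m$ gives to $Q^{-1}(E)$. Both families have sum $1-\gamma$. Divide $[0,1)\setminus U$ into sets $V_E$ of measure $\beta_E$, such that $[Z\circ T]=E$ on a subset of $V_E$ of measure $\min(\alpha_E,\beta_E)$. On $V_E$, let $Z'$ carry the Lebesgue measure to the restriction of $K(M,\ell')-\gamma m$ to $Q^{-1}(E)$. By using distribution functions, these choices can be made measurably in the frozen coordinates.

On $X_i$, the conditional law of $Z'$ given $\FF_t$ is now $K(M,\ell')$. The left-hand side of (c) is at most $\gamma+\frac12\sum_E|\alpha_E-\beta_E|$, which gives (c) on $X_i$. By Lemma \ref{lem-label} (iii), $Z'$ has law $m$ conditionally on $X_i$. It also has law $m$ conditionally on $X_i\cap\{\xi_{t+1}\in U\}$, hence conditionally on the difference $T^{-1}X_{i+1}$ of these two sets. The induction can thus continue, and the claim is proved.

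By (a), the conditional law of $Z'\circ T$ given $\FF_{t+1}$ is $K(Q(Z'),\ell'\circ T)$. By Lemma \ref{lem-label} (i), $(P',Z')$ is a model of order $t+1$.

\smallskip
\emph{Step 4: the estimates.} By the invariance of $\mu$,
\[
e:=\mu([M]\neq[Z])=\mu([Q(Z')]\neq[Z\circ T]).
\]
Let $\Omega:=\{[M]=[Z],\ \ell'=\ell\}\in\FF_t$. By (b), $\mu(X\setminus\Omega)\leq e+2\eps$. On $\Omega$, \eqref{eq-QK} gives
\[
\|Q_*K(M,\ell')-\kappa\|_*\leq\|\kappa_1(Z,\ell)-\kappa\|+C\eps.
\]
Off $\Omega$, we use that $\kappa_1(M,\ell')$ and $\kappa$ both dominate $cm$, and \eqref{eq-QK} bounds the same quantity by $2(1-c)+C\eps$. Integrating (c) and using \eqref{eq-k1}, we get $e\leq(1-c)e+C'\eps$. Thus $e\lesssim\eps/c$.

Since the cells have diameter less than $\eps$ and $1-r<\eps$, it follows that $\E|P'(Z')-Z\circ T|\lesssim\eps/c$. On $\Omega$, by Lemma \ref{lem-label} (ii), the conditional law of $Z'$ given $\FF_t$ is within $C\eps$ of $L\one_{A_{n,\ell}}H_Z$. Together with \eqref{eq-d}, this gives
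\[
\mu(\ell_n(Z')\neq\ell)+\E\,d(Z,Z')\lesssim\eps/c.
\]
Hence $\E|Z'-Z|$ and $\E|f_0(Z',\ell_n(Z'))-f|$ are $\lesssim\eps/c$. As $Z'$ has law $m$, we may take for $h$ any continuous function close to $\zeta\mapsto f_0(\zeta,\ell_n(\zeta))$ in $L^1(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-real}]
Let $P_0=0$ and let $Z_0$ be a function of $\xi_0$ with law $m$. This is a model of order $0$. Choose $\FF_k$-measurable functions $f_k:X\to[0,1]$, $k\geq0$, such that every indicator function is a cluster point of $(f_k)_k$ in $L^1(\mu)$.

Apply Lemma \ref{lem-step} successively to $(P_k,Z_k)$, $f_k$ and $\delta_k$, and call the result $(P_{k+1},Z_{k+1})$ and $h_{k+1}$. Here $\delta_0=\eps/4$. For $k\geq1$, we take $\delta_k\leq\delta_{k-1}/2$ so small that every $Z:X\to\S$ with $\E|Z-Z_k|\leq2\delta_k$ satisfies
\[
\E|P_k(Z)-P_k(Z_k)|+\E|h_k(Z)-h_k(Z_k)|\leq2^{-k}.
\]
Then $Z_k$ converges in $L^1(\mu)$ to a map $\psi:X\to\S$ with law $m$, and $\E|\psi-Z_k|\leq2\delta_k$. Therefore, in $L^1(\mu)$,
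\[
h_{k+1}\circ\psi-f_k\to0\quad\text{and}\quad P_k\circ\psi\to\psi\circ T.
\]
The first relation shows that $\psi$ generates all measurable sets modulo null sets. So $\psi$ is an isomorphism of Lebesgue spaces from $(X,\mu)$ to $(\S,m)$.

The maps $P_k$ converge in Bloch norm to a map $F:\B\to\B$ with components in $\BB_0(\B)$ and $\|F\|_\BB<\eps$. By the second relation, $(P_k)_k$ is a Cauchy sequence in $L^1(m)$, hence in the Hardy space $H^1$. Its limit in $L^1(m)$ is thus $F^*$, and $F^*\circ\psi=\psi\circ T$. In particular, $F$ is inner and measure-preserving.
\end{proof}

\subsection{The entropy of an inner map}

In this subsection, $F$ is a measure-preserving inner map of $\B$. We set
\[
u(z):=\log\frac{1-|F(z)|^2}{1-|z|^2}\quad\text{and}\quad\Lambda(\zeta):=\liminf_{z\to\zeta}u(z),\qquad z\in\B,\ \zeta\in\S.
\]
By the Schwarz lemma, $|F(z)|\leq|z|$, so that $u\geq0$. Assertion (2) of the main theorem is the combination of the next two lemmas.

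\begin{lemma}\label{lem-entropy}
The entropy of $F^*$ is at least $\int_\S\Lambda\,dm-C$, where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
For $g\in H^\infty(\B)$ we have $(g\circ F)^*=g^*\circ F^*$ a.e. Indeed, this is clear for the dilates of $g$, and it passes to the limit in $L^2(m)$ because $m$ is invariant. In particular, the iterates satisfy $(F^k)^*=(F^*)^k$.

Let $(b_t)$ be a Brownian motion in $\C^N$ started at $0$ and stopped on $\S$. Its final position $b_\infty$ has law $m$. For $g\in H^\infty(\B)$, $g(b_t)$ is a continuous bounded martingale with final value $g^*(b_\infty)$. Fix $\delta\in(0,1)$ and set
\[
Z_k:=(F^*)^k(b_\infty),\qquad t_k:=\inf\{t:|F^k(b_t)|=1-\delta\},\qquad Y_k:=F^k(b_{t_k}).
\]
These stopping times precede the exit time. They increase with $k$ by the Schwarz lemma, and so do the associated $\sigma$-algebras $\HH_k$. By optional stopping, the conditional laws of $Z_k$ and of $Z_{k+1}$ given $\HH_k$ are representing measures, on the ball algebra, for $Y_k$ and $F(Y_k)$ respectively.

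Write $\rho(\zeta,\eta):=|1-\langle\zeta,\eta\rangle|$. If a probability measure $\nu$ on $\S$ represents $a\in\B$, then
\begin{equation}\label{eq-rep}
\int\rho\big(\cdot,\tfrac a{|a|}\big)^{1/2}d\nu\leq\sqrt{2(1-|a|)}\quad\text{and}\quad\nu\{\rho(\cdot,\eta)\leq\delta\}\leq\frac{4\delta}{1-|a|},\quad\eta\in\S,
\end{equation}
where $a\neq0$ in the first inequality. To see this, integrate the real parts of $(1-\langle z,a/|a|\rangle)^{1/2}$ and of $(1+\delta-\langle z,\eta\rangle)^{-1}$.

Recall that $\rho^{1/2}$ is a metric on $\S$, and that $m\{\rho(\cdot,\eta)\leq s\}$ is comparable to $s^N$ for $s\leq2$ \cite[Section 5.1]{Ru}. From a maximal $\delta$-separated set we obtain a finite partition of $\S$ into atoms contained in $\rho$-balls of radius $\delta$, such that any $\rho$-ball of radius $2^j\delta$ meets $\lesssim2^{jN}$ atoms. Let $\alpha_k$ and $\beta_k$ be the atoms that contain $Z_k$ and $Y_k/|Y_k|$. Let $J$ be the least integer $j\geq0$ such that $\rho(Z_k,Y_k/|Y_k|)\leq2^j\delta$. By \eqref{eq-rep}, the probability that $J>j$ is $\lesssim2^{-j/2}$. Denoting the Shannon entropy by $H$, we deduce
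\[
H(\alpha_k\mid\beta_k)+H(\beta_k\mid\alpha_k)\lesssim H(J)+\E J+1\lesssim1.
\]
Since $\beta_1,\dots,\beta_k$ are $\HH_k$-measurable,
\begin{align*}
H(\alpha_1,\dots,\alpha_n)&\geq H(\beta_1,\dots,\beta_n)-Cn\geq\sum_{k=0}^{n-1}H(\beta_{k+1}\mid\HH_k)-Cn\\
&\geq\sum_{k=0}^{n-1}H(\alpha_{k+1}\mid\HH_k)-2Cn.
\end{align*}
By the second inequality in \eqref{eq-rep},
\[
H(\alpha_{k+1}\mid\HH_k)\geq\E\log\frac{1-|F(Y_k)|}{4(1-|Y_k|)}\geq\E\,u(Y_k)-\log4.
\]
For $\eps>0$, let $\Lambda_\eps(\zeta):=\min\big(1/\eps,\inf_{|z-\zeta|<\eps}u(z)\big)$. We have $\E|Z_k-Y_k|^2=1-(1-\delta)^2\leq2\delta$, and $Z_k$ has law $m$. Hence $\E\,u(Y_k)\geq\int\Lambda_\eps\,dm-2\delta/\eps^3$. The entropy of $F^*$ is at least $\lim_nH(\alpha_1,\dots,\alpha_n)/n$, so the lemma follows by letting $\delta\to0$ and then $\eps\to0$.
\end{proof}

\begin{lemma}\label{lem-rigid}
If $\Lambda\in L^1(m)$, then $F$ is unitary.
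\end{lemma}

\begin{proof}
If $\Lambda(\zeta)<\infty$, Julia's lemma \cite[Theorem 8.5.3]{Ru} gives
\[
\frac{1-|F(r\zeta)|}{1+|F(r\zeta)|}\leq e^{\Lambda(\zeta)}\frac{1-r}{1+r},\qquad0<r<1,
\]
whence $u(r\zeta)\leq\Lambda(\zeta)$. The function $u$ is plurisubharmonic, because $F$ does not increase the Bergman metric. Thus each dilate of $u$, and therefore $u$ itself, is dominated by the invariant Poisson integral of $\Lambda$. By Kor\'anyi's theorem \cite[Theorem 5.4.8]{Ru} and the definition of $\Lambda$, the function $u$ has the finite admissible limit $\Lambda(\zeta)$ at a.e.\ $\zeta\in\S$. We call such points good.

Let $\vp_a$ be the involutive automorphism of $\B$ that exchanges $0$ and $a$, and let $G_a:=\vp_{F(a)}\circ F\circ\vp_a$. Then $G_a(0)=0$ and
\[
u(\vp_a(z))-u(a)=\log\frac{1-|G_a(z)|^2}{1-|z|^2}+2\log\left|\frac{1-\langle z,a\rangle}{1-\langle G_a(z),F(a)\rangle}\right|.
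\]
Let $a$ tend admissibly to a good point. For fixed $z$, so does $\vp_a(z)$, and the left-hand side tends to $0$. For any limit point $G$ of the maps $G_a$, the function $\log\frac{1-|G(z)|^2}{1-|z|^2}$ is therefore pluriharmonic. Computing its Levi form at $0$, we see that $DG(0)$ is unitary, and then $G$ is linear by Cartan's uniqueness theorem. Consequently, $DG_a(0)$ and $DF(a)$ are eventually invertible, and $DG_a(0)^{-1}D^2G_a(0)\to0$.

On the connected open set $W$ where $DF$ is invertible, define
\[
\Theta_F(z,v):=DF(z)^{-1}D^2F(z)(v,v),\qquad v\in\C^N.
\]
The chain rule reads $\Theta_{f\circ g}(z,v)=\Theta_g(z,v)+Dg(z)^{-1}\Theta_f(g(z),Dg(z)v)$, and $\Theta_f(z,v)\in\C v$ if $f$ is linear fractional. By \cite[Theorem 2.2.2]{Ru}, $D\vp_a(a)$ is the multiplication by $-(1-|a|^2)^{-1}$ on $\C a$ and by $-(1-|a|^2)^{-1/2}$ on its orthogonal complement. It follows that
\[
\langle\Theta_F(a,v),a\rangle=-\langle\Theta_{G_a}(0,v),a\rangle\quad\text{if }v\perp a.
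\]
For a.e.\ $\zeta\in\S$, almost every point of the circle $\T\zeta$ is good. For such a $\zeta$ and $v\perp\zeta$, the function $\lambda\mapsto\langle\Theta_F(\lambda\zeta,v),\zeta\rangle$ is meromorphic in $\D$, and has non-tangential limit $0$ a.e. It vanishes identically by the Lusin--Privalov theorem. By continuity, $\langle\Theta_F(z,v),z\rangle=0$ whenever $z\in W$ and $v\perp z$.

We now polarise this identity. Write $\xi\cdot x=\sum\xi_ix_i$. For fixed $x,y\in\C^N$, the holomorphic function
\[
(z,\xi)\mapsto\xi\cdot\Theta_F\big(z,(\xi\cdot y)x-(\xi\cdot x)y\big)
\]
vanishes for $\xi=\bar z$, hence on all of $W\times\C^N$. So $\xi\cdot v=0$ implies $\xi\cdot\Theta_F(z,v)=0$, that is, $\Theta_F(z,v)\in\C v$. Since $N\geq2$ and $\Theta_F$ is quadratic in $v$, we get $\Theta_F(z,v)=2(\beta(z)\cdot v)v$ for some holomorphic $\beta$. In other words,
\[
\partial_i\partial_jF=\beta_i\,\partial_jF+\beta_j\,\partial_iF.
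\]
Taking a trace gives $\partial_i\log\det DF=(N+1)\beta_i$. Hence a local branch $g$ of $(\det DF)^{-1/(N+1)}$ satisfies $\partial_i\partial_j(gF)=(\partial_i\partial_jg)F$. Differentiating once more, we find $(\partial_i\partial_jg)\,\partial_kF=(\partial_k\partial_jg)\,\partial_iF$. For $k\neq i$ the vectors $\partial_kF$ and $\partial_iF$ are independent, so $g$ and $gF$ are affine.

As $F(0)=0$, we obtain $(g_0+g_1(z))F(z)=Az$ on $\B$, where $g_0\in\C$ and $g_1$, $A$ are linear. Here $g_0\neq0$, for otherwise $F$ would be homogeneous of degree $0$, hence constant. Since $F$ is inner, $|g_0+\lambda g_1(\zeta)|=|A\zeta|$ for all $\zeta\in\S$ and $\lambda\in\T$. This forces $g_1=0$. So $F$ is linear and inner, that is, unitary.
\end{proof}

\section{Further consequences and variations}

\subsection{Invertible and non-mixing inner maps}

If $\|F\|_\BB$ is small and $F(0)=0$, then $\|DF(0)\|<1$, and the iterates of $F$ tend to $0$ locally uniformly. In the disc, an attracting fixed point at the origin forces the boundary map to be exact. In the ball, Theorem \ref{thm-real} gives the following.

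\begin{cor}
Let $N\geq2$. There exist inner maps $F$ of $\B_N$, with components in $\BB_0(\B_N)$ and $F^k\to0$ locally uniformly, such that $F^*$ is a measure-preserving bijection between two subsets of full measure of $\S_N$. One can require, in addition, any one of the following properties:
\begin{enumerate}[(a)]
\item $F^*$ is isomorphic to a two-sided Bernoulli shift;
\item $F^*$ is ergodic but not weakly mixing;
\item $F^*$ is not ergodic;
\item $F^*$ has a prescribed invertible system as a factor.
\end{enumerate}
\end{cor}

Indeed, it suffices to take for $T_0$ the one-point system, an irrational rotation, the identity on two points, or the prescribed system. For such a map $F$, the operator $f\mapsto f\circ F^*$ is an automorphism of the algebra $L^\infty(m_N)$ that sends $H^\infty(\B_N)$ onto a proper subalgebra of itself. The inclusion is proper because otherwise $F$ would have a holomorphic left inverse $\B_N\to\B_N$, which is incompatible with $\|DF(0)\|<1$.

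\subsection{The polydisc, and two open questions}

Assertion (2) of the main theorem does not extend to the polydisc. The inner map $(z_1,z_2)\mapsto(z_1^2z_2,z_1z_2)$ of $\D^2$ induces a hyperbolic automorphism of $\T^2$, whose entropy is finite and positive.

For non-invertible boundary maps, the main theorem identifies the natural extensions: those of the ergodic measure-preserving inner maps of $\B_N$ are exactly the invertible ergodic systems of infinite entropy. We do not know whether every non-invertible ergodic system of infinite entropy is itself isomorphic to a boundary map. Finally, our construction gives injectivity on the sphere, up to a null set, but no control of injectivity inside the ball. We have not been able to decide whether an inner map that is one-to-one on $\B_N$ must be an automorphism.

\begin{thebibliography}{99}

\bibitem{Aa} J. Aaronson, \emph{Ergodic theory for inner functions of the upper half plane}, Ann. Inst. H. Poincar\'e Sect. B \textbf{14} (1978), 233--253.

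\bibitem{Al} A. B. Aleksandrov, \emph{The existence of inner functions in the ball}, Mat. Sb. \textbf{118} (1982), 147--163.

\bibitem{AAN} A. B. Aleksandrov, J. M. Anderson and A. Nicolau, \emph{Inner functions, Bloch spaces and symmetric measures}, Proc. London Math. Soc. \textbf{79} (1999), 318--352.

\bibitem{Au} T. Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. IH\'ES \textbf{128} (2018), 1--119.

\bibitem{BS} S. Bu and W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{CEZ} S. Charpentier, N. Espoullier and R. Zarouf, \emph{Bloch functions with wild boundary behaviour in $\C^N$}, arXiv:2407.08294.

\bibitem{Cr} M. Craizer, \emph{Entropy of inner functions}, Israel J. Math. \textbf{74} (1991), 129--168.

\bibitem{Do} E. Doubtsov, \emph{Little Bloch functions, symmetric pluriharmonic measures and Zygmund's dichotomy}, J. Funct. Anal. \textbf{170} (2000), 286--306.

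\bibitem{Li} A. Limani, \emph{Asymptotic polynomial approximation in the Bloch space}, arXiv:2403.08723.

\bibitem{Lo} E. L{\o}w, \emph{A construction of inner functions on the unit ball in $\C^p$}, Invent. Math. \textbf{67} (1982), 223--229.

\bibitem{Ne} J. H. Neuwirth, \emph{Ergodicity of some mappings of the circle and the line}, Israel J. Math. \textbf{31} (1978), 359--367.

\bibitem{Nu} E. Nummelin, \emph{General irreducible Markov chains and non-negative operators}, Cambridge University Press, 1984.

\bibitem{Or} D. S. Ornstein, \emph{Two Bernoulli shifts with infinite entropy are isomorphic}, Adv. Math. \textbf{5} (1970), 339--348.

\bibitem{Pol} E. A. Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math. \textbf{52}, Part 1 (1991), 163--171.

\bibitem{Pom} Ch. Pommerenke, \emph{On ergodic properties of inner functions}, Math. Ann. \textbf{256} (1981), 43--50.

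\bibitem{Ro} V. A. Rokhlin, \emph{On the fundamental ideas of measure theory}, Mat. Sb. \textbf{25} (1949), 107--150.

\bibitem{Ru} W. Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem{To} B. Tomaszewski, \emph{A construction of inner maps preserving the Haar measure on spheres}, Pacific J. Math. \textbf{115} (1984), 203--215.

\end{thebibliography}

\end{document}
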